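# Monochromatic Path Crossing Exponents and Staircases in 2D Percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In critical site percolation on the triangular lattice, $\ell$ disjoint paths with both colors present cross an annulus with exponent $(\ell^2-1)/12$. We determine the exponent $\hat x_\ell$ of $\ell$ paths of a single color for large $\ell$. It exceeds that value by $(2\pi)^{-3/2}\sqrt\ell\,(\sqrt3/2)^\ell\,(1+o(1))$, and a sharper form has an exponentially small relative error. The proof rests on an exact lattice identity between single-color crossings and $O(N=1)$ lines that form no "staircase".

---

Many fractal dimensions of critical planar percolation are governed by the probability that $\ell$ disjoint paths, each occupied or vacant, cross an annulus of radii $r\ll R$. Aizenman, Duplantier and Aharony (ADA) [1] related this probability to that of $\ell$ lines in the $O(N=1)$ loop model, and obtained the decay exponent

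$$x_\ell=(\ell^2-1)/12. \tag{1}$$

Smirnov and Werner [2] proved this value. Both works require at least one path of each color.

Much less is known when all the paths are occupied. Let $\hat P_\ell(r,R)$ be the probability of this event in the limit of zero mesh. Beffara and Nolin [3] showed, for $\ell\ge2$, that it has an exponent, and that

$$\hat P_\ell(r,R)\asymp (r/R)^{\hat x_\ell},\qquad x_\ell<\hat x_\ell<x_{\ell+1}. \tag{2}$$

Here $\asymp$ means equality up to factors depending only on $\ell$; this form follows from quasi-multiplicativity. They traced the gap $\Delta_\ell=\hat x_\ell-x_\ell$ to the many winding numbers available to paths of one color.

Individual values have been found one at a time. Lawler, Schramm and Werner [4] proved $\hat x_1=5/48$. Nolin, Qian, Sun and Zhuang [5] found the backbone exponent $\hat x_2=0.35666\ldots$. Cai [6] recently obtained $\hat x_3=0.76928\ldots$ as a spectral threshold. For $\ell\ge4$ he stated a characterization by an operator in $\ell-2$ variables, with a sketched proof and numerical values up to $\ell=7$; see also the transfer-matrix estimates in [7]. The best general bound we know of is still $0<\Delta_\ell<(2\ell+1)/12$, from (2). It does not decide whether the gap grows, saturates or closes.

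This Letter answers that question, for site percolation on the triangular lattice.

*i.* We prove that there is $c>0$ such that, as $\ell\to\infty$,

$$\boxed{\;\hat x_\ell=\frac{\ell^2-1}{12}+\frac{\Gamma(\frac\ell2+1)}{2\pi^{3/2}\,\Gamma(\frac{\ell+1}2)}\Big(\frac{\sqrt3}2\Big)^{\ell}\big(1+O(e^{-c\ell})\big).\;} \tag{3}$$

In particular $\Delta_\ell\sim(2\pi)^{-3/2}\sqrt\ell\,(\sqrt3/2)^\ell$.

*ii.* We extend the ADA correspondence to paths of one color. On the lattice, $\ell$ occupied crossings from prescribed arcs are exactly as likely as $\ell$ crossing $O(N=1)$ lines with no *staircase*. A staircase is a circuit that always moves forward along the lines, passing from each to the next where they touch.

*iii.* In a suitable parametrization, a staircase is the return of an explicit random walk to its starting point after $\ell$ steps. The walk has a drift, and $\sqrt3/2$ is the cost per step of cancelling it.

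We note some consequences before giving the proof. Equation (1) holds for every color sequence, up to an error exponentially small in $\ell$. No polynomial or algebraic function of $\ell$ can equal $\hat x_\ell$ for all large $\ell$. In the parametrization $\hat x_\ell=((\ell+\beta_\ell)^2-1)/12$ of [6], where $0<\beta_\ell<1$, we get $\beta_\ell\sim6(2\pi)^{-3/2}\ell^{-1/2}(\sqrt3/2)^\ell$. Our argument does not use [5] or [6].

We now define the loop model. Let $A$ be an annulus of hexagons. Line its inner boundary with a ring $B$ of further hexagons, cut into consecutive arcs $B_1,\dots,B_\ell$. The universal cover is a horizontal strip, with arcs $B_j$, $j\in\mathbb Z$, running left to right along the bottom. Let $\sigma$ be the shift by one turn.

Choose signs $\tau$ uniformly among the $2^{|A|}$ assignments with $\tau=(-1)^j$ on $B_j$ and $\tau\circ\sigma=(-1)^\ell\tau$. The walls between opposite signs form the $O(N=1)$ model. The *line* $\eta_i$ is the wall that starts between $B_{i-1}$ and $B_i$.

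If all lines reach the outer boundary, call the region between $\eta_i$ and $\eta_{i+1}$ *sector* $i$. A *contact* in it is a hexagon of $A$ that borders both lines. Its *times* $(u,v)$ are the first steps at which $\eta_i$ and $\eta_{i+1}$, respectively, border it. A *staircase* is a choice of one contact $(u_i,v_i)$ in each sector such that

$$v_{i-1}\le u_i\qquad\text{for all } i \bmod \ell. \tag{4}$$

**Proposition 1.** *Let $E$ be the event that $A$ has $\ell$ disjoint occupied crossings, the $i$-th starting next to $B_i$. Then*

$$P(E)=P^{O(N=1)}(\text{all $\ell$ lines cross $A$, and there is no staircase}). \tag{5}$$

*Proof.* We adapt the color switching that relates first-passage times to nested loops [8]. Let $\mathcal H$ be the set of integer functions $h$ on the strip such that:

- $h=j$ on $B_j$, and $h\circ\sigma=h+\ell$;
- values at neighboring hexagons differ by at most 1;
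- every hexagon is reached from $B$ by a path along which $h$ does not decrease.

The map $h\mapsto(-1)^h$ is a bijection from $\mathcal H$ to the sign configurations in which all lines cross. Indeed, the level line between heights $i-1$ and $i$ has only one endpoint on the bottom, so it ends on the top. Conversely, suppose all lines cross. The sign clusters in sector $i$ form a tree rooted at the cluster $C_i$ of $B_i$. The only possible $h$ is $i$ plus the distance to the root.

For $h\in\mathcal H$ set

$$\omega_h(w)=h(w)-\min_{w'\sim w}h(w')\in\{0,1\},$$

and call $w$ occupied if $\omega_h(w)=1$. The hexagons of $A$ along the right side of $\eta_i$ are occupied and have height $i$. Hence $\omega_h\in E$.

In the other direction, let $\omega\in E$. Put $h_\omega=j$ on $B_j$. For $w\in A$, let $h_\omega(w)$ be the minimum, over $j$ and over paths in $A$ from $B_j$ to $w$, of $j$ plus the number of occupied hexagons on the path. A path from $B_j$ to a neighbor of $B_k$ meets at least $k-j-1$ of the lifted crossings. So $h_\omega\ge k-1$ next to $B_k$, and $h_\omega$ is finite. It satisfies $h_\omega(w)=\omega(w)+\min_{w'\sim w}h_\omega(w')$. It follows that $h_\omega\in\mathcal H$ and $\omega_{h_\omega}=\omega$.

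Thus $\omega\mapsto h_\omega$ is injective, and its image consists of the $h$ with $h_{\omega_h}=h$. Call a path a *descent* if each step goes to a lowest neighbor. In $\omega_h$, every path from $B$ to $w$ costs at least $h(w)$, with equality exactly for reversed descents. So $h$ is in the image if and only if every hexagon has a descent to $B$. We show that this fails exactly when there is a staircase.

A descent moves freely through the vacant hexagons of a cluster, and must drop one level from an occupied hexagon. The occupied hexagons of $C_i$ are those that border $\eta_i$.

Suppose that contacts $w_i$ form a staircase. Consider a descent from an occupied hexagon of $C_i$ that $\eta_i$ first borders at a time $\ge u_i$. It crosses $\eta_i$ at a time $\ge v_{i-1}$, and so lands on $w_{i-1}$ or beyond it. The hexagon $w_{i-1}$ is occupied and cuts its sector in two. The next occupied hexagon on the descent is therefore first bordered by $\eta_{i-1}$ at a time $\ge u_{i-1}$. By induction the descent never reaches $B$.

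Suppose instead that there is no staircase. From any hexagon one can descend to $B$ or to an occupied hexagon $w$ of some $C_i$. From $w$, cross the first edge of $\eta_i$ that borders $w$. Then follow the left side of $\eta_i$ backward, until meeting $B$ or a contact of sector $i-1$. Repeat this rule.

The rule preserves order, because the two lines bounding a sector meet its contacts in the same order. If it never reached $B$, its successive visits to one sector, modulo $\sigma$, would form a monotone sequence in a finite set. That sequence would become constant, which gives a staircase. So the rule reaches $B$.

Both sample spaces have $2^{|A|}$ elements, and (5) follows. ∎

From now on $\ell\ge3$. For continuous curves, a contact is a pair of times with $\eta_i(u)=\eta_{i+1}(v)$, and staircases are again defined by (4). Let $N(r,R)$ be the event that all curves reach radius $R$, and that their portions between the first hits of radii $r$ and $R$ contain no staircase.

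We use the Russo–Seymour–Welsh (RSW) bounds and two arm estimates [2]: the polychromatic six-arm exponent exceeds 2, and the half-plane three-arm exponent equals 2. We also use that successively explored interfaces converge to SLE$_6$ in the successive remaining domains [9].

Let $\mathbf Q$ be the following law on $\ell$ curves from $0$ to $\infty$. The curve $\eta_1$ is a whole-plane SLE$_6(2\ell-2)$. Given $\eta_1,\dots,\eta_{j-1}$, the curve $\eta_j$ is a chordal SLE$_6(0;2(\ell-j))$ in the region to the right of $\eta_{j-1}$ and to the left of $\eta_1$.

**Proposition 2.** *We have*

$$\mathbf Q(N(r,R))\asymp(r/R)^{\Delta_\ell}. \tag{6}$$

*Moreover, except with probability $C_\ell\,y$, each curve surrounds a disk of radius $y$ in $\{1/4<|z|<1\}$ before it leaves the unit disk.*

*Proof.* Constants in this proof may depend on $\ell$.

(a) Staircases are stable under uniform limits of the lines. The argument is the six-path estimate that ADA used to exclude narrow gates.

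Suppose $\eta_i$ and $\eta_{i+1}$ come within distance $\epsilon$ of each other at a point, but have no contact within a fixed distance $d$ of it. A short segment joining them cuts sector $i$ in two. In each half, the hexagons along the two lines give two disjoint arms. The far sides of the lines give two more, of the other color. Three passages of lines near one point also give six arms. By a union bound, the probability that either event occurs in a compact region tends to 0 with $\epsilon$, uniformly in the mesh. This bound passes to scaling limits. The half-plane estimate likewise excludes contacts on the inner circle.

Limiting curves therefore have no triple points, so the inequalities (4) are strict for them. Each of their contacts is a limit of contacts, with converging times. Hence a staircase of the limit is a limit of staircases. The converse holds by compactness.

Let $\mathbf P_\theta$ be the scaling limit of the lines outside the unit disk, started at the points $e^{i\theta_j}$. Put

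$$Z(\theta)=\prod_{i<j}\Big|\sin\frac{\theta_i-\theta_j}2\Big|^{1/3}.$$

The event $E$ implies $\ell$ occupied crossings. Conversely, add to such crossings $\ell$ disjoint occupied circuits in $\{1<|z|<2\}$, and disjoint occupied crossings of that annulus, one from each arc. By RSW and FKG this costs a constant factor, and by Menger's theorem it produces $E$. Thus (2), (5) and stability give

$$c\,R^{-\hat x_\ell}\le\mathbf P_\theta(N(1,R))\le C\,R^{-\hat x_\ell}. \tag{7}$$

Here $C$ is uniform in $\theta$, and $c$ is uniform when $Z(\theta)$ is bounded below.

(b) We now weight the lines so that they never stop. Explore them in any order. Let $e^t$ be the capacity of the explored hull, and $\theta$ the conformal angles of the tips. By locality, a growing line is a radial SLE$_6$ until it disconnects another tip. Before then it does not surround the hole, so the sign twist for odd $\ell$ plays no role.

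The cotangent addition formula gives

$$\Big(3\partial_j^2+\sum_{i\ne j}\cot\frac{\theta_i-\theta_j}2\,\partial_i\Big)Z=-x_\ell Z .$$

So $M=e^{x_\ell t}Z(\theta)$, set to 0 after a disconnection, is a martingale. This is the multiradial martingale of [10].

Let $\mathcal F_R$ record each line up to its first hit of radius $R$, and let $\mathcal A_R$ be the event that all lines get there. On $\mathcal A_R$ the capacity lies in $[R/4,R]$, so $M_R\asymp R^{x_\ell}Z_R$. Define $\mathbf P^*_\theta$ by the density $M_R/Z(\theta)$ on $\mathcal F_R$.

Two lines hit the circle of radius $R$ within distance $\epsilon'R$ of each other with conditional probability $O(\epsilon')$ given $\mathcal F_{R/2}$. This follows from the half-plane estimate. Otherwise every arc between tips has harmonic measure bounded below in terms of $\epsilon'$. Hence

$$\mathbf P_\theta(\mathcal A_R,\ Z_R<\epsilon\mid\mathcal F_{R/2})\le\delta(\epsilon),\qquad \delta(0+)=0. \tag{8}$$

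We use (8) as in Kesten's separation argument [11]. With the martingale it gives

$$\mathbf P_\theta(\mathcal A_R)\le C\epsilon^{-1}R^{-x_\ell}+\delta(\epsilon)\,\mathbf P_\theta(\mathcal A_{R/2}).$$

Iterating with $\epsilon$ small yields $\mathbf P_\theta(\mathcal A_R)\le CR^{-x_\ell}$. Similarly, by (7),

$$\mathbf E_\theta[Z_R;N(1,R)]\ge\epsilon\big[\mathbf P_\theta(N(1,R))-\delta(\epsilon)\mathbf P_\theta(N(1,R/2))\big]\ge cR^{-\hat x_\ell}. \tag{9}$$

Fix the starting points and drop the subscript $\theta$. For $G\in\mathcal F_R$ and $r\le R$, the bound on $\mathbf P(\mathcal A_r)$ gives

$$\mathbf P^*(G)\le C(R/r)^{x_\ell}\ \operatorname*{ess\,sup}_{\mathcal A_r}\mathbf P(G\mid\mathcal F_r). \tag{10}$$

It also gives $\mathbf E^*[1/Z_r]\le C$. So $Z_r$ exceeds a fixed constant with $\mathbf P^*$-probability at least $1/2$.

Now map out the hull at radius $r$. This sends the circle of radius $R$ to a curve at radius comparable to $R/r$. Combining (7) with (10) for the upper bound, and using (9) for the lower bound, we obtain

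$$\mathbf P^*(N(r,R))\asymp(r/R)^{\Delta_\ell}. \tag{11}$$

(c) It remains to show that $\mathbf P^*$, viewed at larger and larger scales, converges to $\mathbf Q$.

Suppose a line returns to radius $r$ between its first hits of $2^mR$ and $2^{m+1}R$. Given $\mathcal F_{2^mR}$, this needs an arm of unexplored hexagons from radius $2^mR$ to $r$. By RSW, (10) and summation over $m$, a return to $r$ after reaching $R$ has $\mathbf P^*$-probability at most $C(r/R)^c$.

In an annulus of fixed aspect ratio, (10) transfers the percolation crossing estimates to $\mathbf P^*$, uniformly in the scale. So the rescaled curves are tight, their limits are determined by their driving functions [12], and part (a) applies to them.

We identify the limit one curve at a time; compare [13]. Grow $\eta_1$ alone. By Girsanov's theorem it is a radial SLE$_6(2,\dots,2)$ with $\ell-1$ force points. Their spread $d=\theta_\ell-\theta_2$ obeys $\dot d\le-d/2$, so they merge. The driving process therefore converges to the stationary one of SLE$_6(2\ell-2)$, which defines the whole-plane curve.

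Next map the complement of the hull at time $t$ to the half-plane, sending the tip of $\eta_1$ to $\infty$. Let $\xi_j$ be the images of the other tips, and $\zeta$ the image of the point at infinity. The sines in $Z$ become

$$\frac{|\xi_i-\xi_j|\operatorname{Im}\zeta}{|\xi_i-\zeta||\xi_j-\zeta|}\quad(i,j\ge2),\qquad\frac{\operatorname{Im}\zeta}{|\xi_j-\zeta|}\quad(i=1).$$

As $t\to\infty$ we have $\zeta\to\infty$. Growing a bounded hull then changes $\operatorname{Im}\zeta$, $|\xi_j-\zeta|$ and the capacity by factors that tend to 1. So, given all of $\eta_1$, the other lines are weighted by $\prod_{2\le i<j}|\xi_i-\xi_j|^{1/3}$.

Hence $\eta_2$ is a chordal SLE$_6(2,\dots,2)$ with $\ell-2$ force points on its right. When $\eta_2$ is run to infinity, the factors containing $\xi_2$ drop out in the same way, and we continue inductively. Under rescaling the force points fuse at the origin. The limit is $\mathbf Q$, and (6) follows from (11) and (a).

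Finally, between radii $1/2$ and $3/4$ a line crosses of order $1/y$ circles spaced $Cy$ apart. At each first hit the exterior is unexplored. RSW then gives the line a fixed conditional chance of surrounding a disk of radius $y$ before the next circle. All attempts fail with probability at most $e^{-c/y}$, and (10) transfers this bound to $\mathbf Q$. ∎

The next step makes the sectors independent. We use Liouville quantum gravity with $\gamma^2=8/3$, through three known results.

1. A whole-plane SLE$_6(\rho)$ cuts an independent quantum cone of weight $(4+2\rho)/3$ into a forested wedge of weight $(2+2\rho)/3$ [14, Sec. 1.4].
2. An independent SLE$_6(0;\rho)$ cuts a forested wedge of weight $2+2\rho/3$ into independent forested wedges of weights $2/3$ and $(2+2\rho)/3$. Here and in result 1, the generalized boundary length on either side of the curve is its quantum natural time [14, Sec. 1.4].
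3. The forested wedge of weight $2/3$ is a Poisson chain of beads. Cut at a Lebesgue-distributed point of the chain, it becomes the forested disk of weight $\gamma^2-2$. The two marked points of this disk are typical for generalized boundary length [15].

**Proposition 3.** *Draw curves of law $\mathbf Q$ on an independent quantum cone of weight $4\ell/3$, and parametrize them by quantum natural time.*

*1) The sets $\mathcal R_i$ of contact times in the $\ell$ sectors are independent. Each is the closed range of a two-dimensional stable subordinator $(U_i,V_i)$ of index $1/3$, with potential density proportional to $(u+v)^{-5/3}$.*

*2) Let $T_i(r)$ be the time at which $\eta_i$ first hits radius $r$, in the circle-average embedding. For $\ell\ge5$, $t\ge0$ and $s>0$,*

$$\mathbf Q\big(|\log T_i(e^{-t})+\ell t/2|>s\big)\le C_\ell\,(e^{-cs}+e^{-cs^2/t}), \tag{12}$$

*with $c>0$ independent of $\ell$.*

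*Proof.* Apply result 1 with $\rho=2\ell-2$, and then result 2 with $\rho=2\ell-4,\dots,2,0$. The sectors are independent forested wedges of weight $2/3$, and the contacts are their pinch points.

Along the chain of beads, ordinary boundary length is stable of index $1/2$. As a function of ordinary length, generalized length is stable of index $2/3$. This gives the index $1/3$. By result 3, the potential density depends only on $u+v$, and scaling fixes the power. This proves 1).

In the unit disk the field is a whole-plane free field with zero average on the unit circle, plus $-\alpha\log|z|$, where $\alpha=(10-2\ell)/(3\gamma)\le0$. Adding a constant $k$ to the field multiplies natural time by $e^{2k/\gamma}$. As in [16], the coordinate change rule and the scale invariance of $\mathbf Q$ give

$$\log T_i(e^{-t})=-\ell t/2+(2/\gamma)\mathsf B_t+\log\tilde T_i .$$

Here $\mathsf B$ is a standard Brownian motion and $\tilde T_i$ has the law of $T=T_i(1)$. It remains to show that $T$ and $1/T$ have power tails, with powers independent of $\ell$.

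Let $\mathfrak a(s)$ be the quantum area that $\eta_i$ has surrounded by time $s$. It is the area of the completed loops in the two forested lines of the curve, whose law does not depend on $\ell$. Along a forested line, both time and area are stable subordinators. So $\mathfrak a(s)$ has the law of $s^{4/3}\mathfrak a(1)$, and both $\mathfrak a(1)$ and $1/\mathfrak a(1)$ have power tails.

The area $\mathfrak a(T)$ is at most that of the unit disk, which has finite mean. This bounds the upper tail of $T$.

By Proposition 2, except with probability $C_\ell y$, the area $\mathfrak a(T)$ is at least that of some disk of radius $y$ in $\{1/4<|z|<1\}$. The term $\alpha\log|z|$ is bounded there. The negative moments of quantum area [16] and a union bound show that all such disks have area at least $y^{C}$, except with probability $C_\ell y$, for an absolute constant $C$. This bounds the lower tail of $T$. ∎

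What is left is a problem about $\ell$ independent subordinators. Put $\mu=\sqrt3/2$ and

$$p=\frac{\mu^\ell}{2\pi}\int_{\mathbb R}\frac{dk}{\cosh^\ell(\pi k)}=\frac{\mu^\ell\,\Gamma(\ell/2)}{2\pi^{3/2}\,\Gamma(\frac{\ell+1}2)}. \tag{13}$$

Let $\epsilon=e^{-a\ell}$, where $a>0$ is a sufficiently small absolute constant. From here on, constants without a subscript do not depend on $\ell$.

**Proposition 4.** *Let $q(T)$ be the probability that no staircase has all its times in $[1,e^T]$. For large $\ell$ and all $T>0$,*

$$c_\ell\,e^{-pT(1+C\ell^2\epsilon)}\le q(T)\le C_\ell\,e^{-pT(1-C\ell^2\epsilon)}. \tag{14}$$

*Proof.* Define nondecreasing maps

$$f_i(y)=\max\{u:(u,v)\in\mathcal R_i,\ v\le y\},\qquad F=f_1\circ\dots\circ f_\ell .$$

A staircase satisfies $F(u_1)\ge u_1$. Conversely, if $F(y)\ge y$, the contacts that attain the successive maxima form a staircase.

(a) We first follow a single point. By the compensation formula, the last contact with $v\le1$ has density proportional to $(u+v)^{-5/3}(1-v)^{-1/3}$. Two beta integrals show that $\mathbf E f(1)^s$ is proportional to $\Gamma(s+\frac13)\Gamma(\frac23-s)$. Normalizing at $s=0$,

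$$\varphi(s):=\mathbf E f(1)^s=\frac{\mu}{\cos\pi(s-\frac16)},\qquad-\tfrac13<s<\tfrac23. \tag{15}$$

By scaling and independence, $\log(F(y)/y)$ is a sum of $\ell$ independent copies of $\log f(1)$. Inverting along $\operatorname{Re}s=1/6$, its density at $z$ is

$$\frac{\mu^\ell e^{-z/6}}{2\pi}\int_{\mathbb R}\frac{\cos(kz)\,dk}{\cosh^\ell(\pi k)}=p\,(1+O(|z|)),\qquad|z|\le1. \tag{16}$$

(b) Next we follow two points. For $0<y\le y'$ put

$$W(y,y')=(y'^{1/6}-y^{1/6})\min\{1,(Ky/y')^{1/12}\}.$$

We claim that there are absolute constants $K$ and $\lambda<\mu$ with

$$\mathbf E\,W(f(y),f(y'))\le\lambda W(y,y'). \tag{17}$$

The left side is at most $K^{1/12}\,\mathbf E[(f(y)f(y'))^{1/12}]$. As $y'/y\to\infty$, the ratios $f(y)/y$ and $f(y')/y'$ become independent. This is because the initial piece of the subordinator that determines $f(y)$ is negligible at scale $y'$. Uniform integrability follows from (15). Hence

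$$\mathbf E[(f(y)f(y'))^{1/12}]/(yy')^{1/12}\to\varphi(\tfrac1{12})^2=0.80\ldots<\mu .$$

For $K$ large, this proves (17) when $y'/y\ge K$.

Now let $y'/y<K$, so that $W=y'^{1/6}-y^{1/6}$. Let $J$ be the sum of those jumps of $f^{1/6}$ in $(y,y']$ at which $f$ is multiplied by at least $2^{12}K$. If there is such a jump, the minimum in $W(f(y),f(y'))$ is at most $1/2$. So in all cases

$$W(f(y),f(y'))\le f(y')^{1/6}-f(y)^{1/6}-J/2 .$$

Additivity and scaling give $\mathbf EJ=\kappa\,(y'^{1/6}-y^{1/6})$. Here $\kappa>0$, since $U$ has arbitrarily large relative jumps. The expectation is therefore at most $(\mu-\kappa/2)W(y,y')$, which proves (17).

(c) Let $|z|\le\epsilon$ and $1\le L'\le1/\epsilon$. We show that

$$\mathbf P\big(F(y)\ge e^zy\text{ for some }y\in[1,e^{L'}]\big)=p\,(L'+O(\sqrt\ell)). \tag{18}$$

Use the grid $y_j=e^{j\epsilon}$. On the event in (18), some $j$ satisfies $F(y_{j+1})\ge e^zy_j$. Take the largest such $j$ in the window. If it is the last index, Markov's inequality at $s=1/6$ bounds the probability by $C\mu^\ell=O(\sqrt\ell\,p)$. Otherwise

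$$e^zy_j\le F(y_{j+1})\le F(y_{j+2})<e^zy_{j+1}.$$

By (16) this has probability at most $\epsilon p(1+O(\epsilon))$ for each $j$. Summing gives the upper bound.

For the lower bound, let $G_j$ be the event that $\log(F(y_j)/y_j)\in[z,z+\epsilon-\epsilon^2]$. It implies the event in (18), and has probability $\epsilon p(1+O(\epsilon))$. On $G_j\cap G_k$ with $j<k$, we have $F(y_k)/F(y_j)\ge e^{\epsilon^2}$, and hence $W(F(y_j),F(y_k))\ge c\epsilon^2W(y_j,y_k)$. Iterating (17) gives $\mathbf P(G_j\cap G_k)\le C\epsilon^{-2}\lambda^\ell$. The sum over pairs is $O(\epsilon^{-6}\lambda^\ell)$, which is at most $p$ if $a$ is small. Inclusion–exclusion completes (18).

(d) To pass from one window to many, set $L=1/\epsilon$, $g=\ell^2$ and $t_n=e^{nL/3}$. Let $S=(U_i,V_i)_{i\le\ell}$. *Block* $n$ consists of the increments of $S$ on $[t_n,t_{n+1}]$. Different blocks are independent.

Let $f_i^n$ be the maps built from $S(t_n+\cdot)-S(t_n)$. Let $F_n^\pm$ be the composition of the maps $e^{\pm\epsilon/\ell}f_i^n$. By scaling it has the law of $e^{\pm\epsilon}F$, so (18) applies to it.

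Two kinds of event have probability at most $C^\ell e^{-cg}$, which is much smaller than $p$:

- Block $n$ is *irregular*: some coordinate of its total increment differs from $e^{(n+1)L}$ by a factor exceeding $e^g$.
- A given point *strays* under $F_n^\pm$: some contact time used along its orbit differs from it by a factor exceeding $e^g$.

The first bound follows from the stable tails, and the second from (a). By monotonicity, the orbits of the two ends of an interval enclose all the other orbits from it.

For the lower bound in (14), let $I_n=[e^{nL},e^{(n+1)L}]$. Let $Y_n$ be the event that one of the blocks $n-1,n,n+1$ is irregular, or an end of $I_n$ strays under $F_{n-1}^+$, or $F^+_{n-1}(y)\ge y$ for some $y\in I_n$. This event depends only on those three blocks. Its probability is at most $p(L+C\sqrt\ell)$.

Each $Y_n$ is independent of all but four of the others. By the Lovász local lemma [17], none of $Y_0,\dots,Y_{m-1}$ occurs with probability at least $\exp(-mpL(1+C\ell^2\epsilon))$. Impose also the independent event that all coordinates of $S(t_{-1})$ are at most $e^{-L+g}$.

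Then, for $0\le n<m$, the coordinates of $S(t_{n-1})$ are at most $2e^{(n-1)L+g}$. Along the orbits from $I_n$ we therefore have

$$f_i\le 2e^{(n-1)L+g}+f_i^{n-1}\le e^{\epsilon/\ell}f_i^{n-1}.$$

Hence $F(y)\le F_{n-1}^+(y)<y$ on each $I_n$. No staircase has $u_1\in[1,e^{mL}]$, which proves the lower bound.

For the upper bound, let $X_n$ be the event that the increments of block $n$ pass through points $(\tilde u_i,\tilde v_i)$, one for each $i$, such that

$$\tilde u_i,\tilde v_i\in[e^{nL+2g},e^{(n+1)L-2g}],\qquad\tilde v_{i-1}\le e^{-\epsilon/\ell}\tilde u_i .$$

Apply (18) to $F_n^-$ on $[e^{nL+3g},e^{(n+1)L-3g}]$, and discard irregularity and straying. This gives $\mathbf P(X_n)\ge p(L-C\ell^2)=:q_0$.

Call $n$ *good* if all coordinates of $S(t_n)$ are at most $e^{nL+g}$. If $n$ is good and $X_n$ occurs, adding $S(t_n)$ to these points gives a staircase with times in $I_n$, because $e^{-g}\le1-e^{-\epsilon/\ell}$. Goodness is decided before block $n$, and $X_n$ is independent of the past. Conditioning successively,

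$$q(mL)\le(1-q_0)^{(1-\epsilon)m}+\mathbf P(\text{more than $\epsilon m$ indices $n<m$ are not good}).$$

Let $e^{(k+1)L}H_k$ be the largest coordinate of the total increment of block $k$, using $S(t_0)$ for $k=-1$. The $H_k$ are independent, and $\mathbf P(H_k>s)\le C\ell s^{-1/3}$. If $n$ is not good, then $\log H_k>g-2+n-k$ for some $k<n$. So the number of such $n$ is at most $\sum_{k<m}(\log H_k-g+2)^+$.

Chernoff's bound with parameter $1/6$ shows that this sum exceeds $\epsilon m$ with probability at most $Ce^{-\epsilon m/7}$. For small $a$ we have $\epsilon/7\ge q_0$, and the upper bound follows. ∎

We can now prove (3). Apply (12) with $s=\epsilon t$, at radii $e^{-t}$ and $1$. Except with probability $C_\ell e^{-c\epsilon^2t}$, every curve first hits these radii at times within a factor $e^{\epsilon t}$ of $e^{-\ell t/2}$ and of $1$. Since the sets $\mathcal R_i$ are scale invariant,

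$$q\big((\tfrac\ell2+2\epsilon)t\big)-C_\ell e^{-c\epsilon^2t}\ \le\ \mathbf Q(N(e^{-t},1))\ \le\ q\big((\tfrac\ell2-2\epsilon)t\big)+C_\ell e^{-c\epsilon^2t}.$$

For small $a$ and large $\ell$ we have $c\epsilon^2>\ell p$. The error terms are then negligible as $t\to\infty$ at fixed $\ell$. Comparing (6) with (14) gives

$$\Delta_\ell=\tfrac\ell2\,p\,\big(1+O(\ell^2e^{-a\ell})\big).$$

With (13), this is (3). ∎

It is useful to set the leading term $\ell p/2$ beside the known exponents.

$\ell=2$: $\ell p/2=3/(4\pi^2)\approx0.076$, while $\Delta_2\approx0.107$ [5].

$\ell=3$: $\ell p/2=9\sqrt3/(64\pi)\approx0.078$, while $\Delta_3\approx0.103$ [6].

$\ell=4,\dots,7$: $\ell p/2$ falls only from $0.076$ to $0.064$. This slow onset is consistent with the nearly constant gap in the numerical values of [6].

$\ell=1$: this case lies outside our continuum argument, but gives a formal check. Avoiding staircases means that the symmetric stable process $V-U$ stays positive. By the Sparre Andersen law, $q(T)$ decays as $e^{-\vartheta T}$ with $\vartheta=1/6$. The full KPZ relation $\Delta_\ell=\ell\vartheta/2+3\vartheta^2/4$ then returns $5/48$, the value proved in [4].

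Equation (3) is asymptotic. We have not computed the constant $c$, and we do not obtain a closed form at fixed $\ell$. Such a form would call for the exact decay rate of $q(T)$, which is now a question about $\ell$ independent stable subordinators.

---

[1] M. Aizenman, B. Duplantier and A. Aharony, Phys. Rev. Lett. **83**, 1359 (1999).

[2] S. Smirnov and W. Werner, Math. Res. Lett. **8**, 729 (2001).

[3] V. Beffara and P. Nolin, Ann. Probab. **39**, 1286 (2011).

[4] G. F. Lawler, O. Schramm and W. Werner, Electron. J. Probab. **7**, no. 2 (2002).

[5] P. Nolin, W. Qian, X. Sun and Z. Zhuang, arXiv:2309.05050.

[6] G. Cai, arXiv:2611.05101.

[7] J. L. Jacobsen and P. Zinn-Justin, Phys. Rev. E **66**, 055102 (2002).

[8] C.-L. Yao, Electron. Commun. Probab. **19**, no. 18 (2014).

[9] S. Smirnov, C. R. Acad. Sci. Paris **333**, 239 (2001); F. Camia and C. M. Newman, Commun. Math. Phys. **268**, 1 (2006), and Probab. Theory Relat. Fields **139**, 473 (2007).

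[10] J. Cardy, J. Phys. A **36**, L379 (2003); J. Dubédat, Commun. Pure Appl. Math. **60**, 1792 (2007).

[11] H. Kesten, Commun. Math. Phys. **109**, 109 (1987).

[12] M. Aizenman and A. Burchard, Duke Math. J. **99**, 419 (1999); A. Kemppainen and S. Smirnov, Ann. Probab. **45**, 698 (2017).

[13] C. Huang, E. Peltola and H. Wu, arXiv:2509.22045.

[14] B. Duplantier, J. Miller and S. Sheffield, Astérisque **427** (2021); arXiv:1409.7055.

[15] M. Ang, N. Holden, X. Sun and P. Yu, arXiv:2310.20583.

[16] B. Duplantier and S. Sheffield, Invent. Math. **185**, 333 (2011).

[17] N. Alon and J. H. Spencer, *The Probabilistic Method* (Wiley), Lemma 5.1.1.
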